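\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\nth}{\|\vartheta\|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Whitham Asymptotics of the JMMS Equation \\ to All Orders}
\author{Claude}
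\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of the JMMS equation with a small parameter $\eps$ are proved
to be modulated Abelian functions, in any rank and for any number of
poles, as long as the modulated spectral curve stays smooth. The
multiscale expansion holds to all orders on complex time domains of fixed
size, and optimal truncation leaves an exponentially small error. The
modulation obeys Krichever's real equation. Takasaki's holomorphic
equation holds along certain paths, but on no open set of times. The
growth of the tau function and the density of movable poles are also
determined.
\end{abstract}

\section{Introduction}

The purpose of this paper is to turn the Whitham description of the
Jimbo-Miwa-M\^ori-Sato (JMMS) equation \cite{JMMS} into a theorem.
Takasaki \cite{T1,T2} inserted a small parameter $\eps$ into the
Schlesinger and JMMS equations and argued heuristically that their
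solutions are Abelian functions of a slowly moving spectral curve. His
modulation equation keeps the $\sfA$-periods of $dS=\mu\,d\lambda$
constant. Krichever \cite{Kr} later obtained a different law by formal
averaging: the real parts of all periods are constant. Neither argument
shows that an actual solution follows the modulated one.

Proofs are known for the Painlev\'e equations, where the curve is elliptic
\cite{JK,FIKN}. The closest is Shimomura's \cite{Sh} for the fifth
equation at large times, the first nontrivial case of the JMMS equation.
Theta function asymptotics are also known for special solutions
\cite{DIZ,BM}. In general, topological recursion provides formal series of
theta functions \cite{EM,BE,Iw,EGMO}. Recent analytic work in this
direction treats power series solutions, whose curve is degenerate
\cite{AMNO}, or assumes summability \cite{IT}. We know of no earlier proof
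for general solutions in higher genus.

We give such a proof for the JMMS equation, to all orders and with an
exponentially small remainder (Section 7). We then obtain the asymptotics
of the tau function, also near its zeros, and the distribution of poles
(Section 8). Several ingredients are borrowed. Conservation of WKB periods
is familiar from the Painlev\'e case \cite{FIKN,Iw}, and so are detours
around poles \cite{JK,Sh}. The Szeg\H{o} kernel is used as in
\cite{Ko,BE}, and optimal truncation of adiabatic invariants as in
\cite{Ne}. What makes the proof work in any genus is that the truncated
WKB periods form a complete system of coordinates. Their real parts
determine the curve, and their imaginary parts a point of its Jacobian. No
averaging is performed, so neither small divisors nor Stokes graphs enter.

\section{JMMS Equation with Small Parameter}

This section fixes the notation, which mostly follows \cite{T2}. Let
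$r\ge2$, $N\ge1$ and $(r,N)\ne(2,1)$. The times
\[
  x=(x_1,\dots,x_m)=(T_1,\dots,T_N,U_1,\dots,U_r),\qquad m=N+r,
\]
range over the set $\calX$ where the $T_i$ are distinct and the $U_\alpha$
are distinct. The unknowns are $r\times r$ matrices $A_1,\dots,A_N$. Let
$E_\alpha$ be the diagonal matrix units, $U=\sum U_\alpha E_\alpha$,
$A_\infty=-\sum A_i$, and
\begin{gather*}
  M=U+\sum_{i=1}^N\frac{A_i}{\lambda-T_i},\qquad
  W_{T_i}=-\frac{A_i}{\lambda-T_i},\\
  W_{U_\alpha}=\lambda E_\alpha-\sum_{\beta\ne\alpha}
   \frac{E_\alpha A_\infty E_\beta+E_\beta A_\infty E_\alpha}
        {U_\alpha-U_\beta}.
\end{gather*}
For $\eps>0$ the JMMS equation reads
\begin{equation}\label{jmms}
  \eps\frac{dM}{dx_j}=\eps\,\rd_\lambda W_j+[W_j,M].
\end{equation}
Let $\rd_j$ denote the derivative in $x_j$ with the $A_i$ held fixed, so
that $\rd_jM=\rd_\lambda W_j$. Let $X_j$ be the isospectral vector field,
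$X_jM=[W_j,M]$. Along solutions, $\eps\,d/dx_j$ acts as
\[
  D_j=X_j+\eps\,\rd_j .
\]
The eigenvalues $\theta_{i\alpha}$ of $A_i$ and the numbers
$\kappa_\alpha=-(A_\infty)_{\alpha\alpha}$ are conserved. We call them the
\emph{exponents}. They satisfy
$\sum\kappa_\alpha=\sum\theta_{i\alpha}$.

The Hamiltonians are
\begin{align*}
  H_{T_i}&=\Tr UA_i+\sum_{k\ne i}\frac{\Tr A_iA_k}{T_i-T_k},\\
  H_{U_\alpha}&=\sum_iT_i(A_i)_{\alpha\alpha}+\sum_{\beta\ne\alpha}
   \frac{(A_\infty)_{\alpha\beta}(A_\infty)_{\beta\alpha}}
        {U_\alpha-U_\beta}.
\end{align*}
By inspection $\rd_jH_k=\rd_kH_j$. The Hamiltonians are spectral
invariants: if $\mu_\alpha$ are the eigenvalues of $M$ near
$\lambda=\infty$, then
\begin{equation}\label{Hspec}
  H_{T_i}=\Res_{\lambda=T_i}\tfrac12\Tr M^2\,d\lambda,\qquad
  \mu_\alpha=U_\alpha+\frac{\kappa_\alpha}{\lambda}
     +\frac{H_{U_\alpha}}{\lambda^2}+\cdots .
\end{equation}
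The tau function is defined by $\eps^2d\log\tau=\sum H_j\,dx_j$.

For the solutions under study we assume
$\theta_{i\alpha}-\theta_{i\beta}\notin\eps\bfZ$ for $\alpha\ne\beta$.
This is used only to quote the Painlev\'e property \cite{Mi,Pa}: on the
universal cover $\tilde\calX$ the function $\tau$ is holomorphic, and the
solution is meromorphic with poles exactly at the zeros of $\tau$. (The
case $\eps=1$ of the references is reached by dividing $A_i$ and $U$ by
$\eps$.)

\section{Isospectral Problem}

Put $f=\prod(\lambda-T_i)$ and $y=f\mu$. The spectral curve
\[
  C:\quad F(\lambda,y)=\det(y-fM)=0
\]
is taken in the total space of $\mathcal O(N)$, with projection
$\pi:C\to\bfC P^1$. We consider only smooth $C$. Such a curve is
connected, of genus $g=(r-1)(rN-2)/2\ge1$, and has $r$ points
$\infty_\alpha$ over $\lambda=\infty$.

The times and exponents fix the polynomials $F(T_i,y)$, and also the two
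leading terms in $\lambda$ of the coefficient of each power of $y$. The
admissible $F$ therefore form an affine space with directions
\[
  \delta F=f\sum_{s=2}^rp_s(\lambda)y^{r-s},\qquad
  \deg p_s\le(s-1)N-2 .
\]
It has dimension $g$, and we write $h$ for its points. At fixed $\lambda$,
the variation of $dS=\mu\,d\lambda$ is
$-\sum p_sy^{r-s}d\lambda/F_y$. These are exactly the holomorphic
differentials on $C$.

Choose a symplectic basis of cycles $\sfA_I,\sfB_I$ that avoid the points
over $T_1,\dots,T_N,\infty$. Let $\omega=(\omega_I)$ be the normalized
holomorphic differentials, $\calT$ the period matrix, and $\vartheta(z)$
the Riemann theta function. Set
\[
  Z_0=(a,b)=\Bigl(\oint_{\sfA_I}dS,\ \oint_{\sfB_I}dS\Bigr)\in\bfC^{2g}.
\]
The two halves of any $2g$-vector will carry superscripts $a$ and $b$. By
the last paragraph, $(x,a)$ are local coordinates on the space of curves,
and $\rd b/\rd a=\calT$. Define vectors $V_j\in\bfC^g$ by
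\begin{equation}\label{db}
  db-\calT da=2\pi\ii\,v,\qquad v=\sum_jV_j\,dx_j .
\end{equation}
Then, with $\zeta=1/\lambda$,
\begin{equation}\label{V}
  V_j=\frac{\rd H_j}{\rd a},\qquad
  V_{U_\alpha}=-\frac{\omega}{d\zeta}(\infty_\alpha)\ne0 .
\end{equation}
By continuity it suffices to check this when each $A_i$ has distinct
eigenvalues, so that there are $r$ points $p_{i\alpha}$ over $T_i$. Let
$d\Omega_j$ be the derivative of $dS$ in $x_j$ at fixed $\lambda$ and $a$.
It has zero $\sfA$-periods. Its only singular parts are
$\theta_{i\alpha}d\lambda/(\lambda-T_i)^2$ at the $p_{i\alpha}$ if
$x_j=T_i$, and $d\lambda$ at $\infty_\alpha$ if $x_j=U_\alpha$. The
bilinear relations give
$V_{T_i}=\sum_\alpha\theta_{i\alpha}(\omega/d\lambda)(p_{i\alpha})$ and
the stated $V_{U_\alpha}$. Varying (\ref{Hspec}) by
$\delta\mu\,d\lambda=\omega_I$ gives the same values. Finally
$V_{U_\alpha}\ne0$ because the $\omega_I$ have no common zero.

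We next recover $M$ from $C$ and a vector $z$ with $\vartheta(z)\ne0$. Let
$E(p,q)$ be the prime form \cite{Fay}, with the sign for which it behaves
like $p-q$ in a local coordinate. The Szeg\H{o} kernel
\[
  \calS(p,q)=\frac{\vartheta\bigl(z+\int_q^p\omega\bigr)}
                  {\vartheta(z)E(p,q)}
\]
is a half-differential in each variable. In $p$ it has, up to signs, the
multiplier $1$ along $\sfA_I$ and $e^{-2\pi\ii z_I}$ along $\sfB_I$. In
$q$ it has the inverse multipliers. Define a column $\psi_0$ and a row
$\psi_0^*$ by
\[
  \psi_{0,\alpha}(p)=
    \frac{\calS(p,\infty_\alpha)}{\sqrt{d\lambda(p)}\sqrt{d\zeta}},\qquad
  \psi^*_{0,\alpha}(p)=
    \frac{\calS(\infty_\alpha,p)}{\sqrt{d\lambda(p)}\sqrt{d\zeta}} .
\]
The residue theorem for the differential
$\lambda(s)\calS(p,s)\calS(s,q)$ gives
\[
  \psi_0^*(q)\psi_0(p)=
   \frac{(\lambda(p)-\lambda(q))\,\calS(p,q)}
        {\sqrt{d\lambda(p)}\sqrt{d\lambda(q)}} .
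\]
Thus $\psi_0^*(q)\psi_0(p)=\delta_{pq}$ in an unramified fibre of $\pi$.
Expanding at $p=q$ gives
\begin{equation}\label{berry}
  \psi_0^*\,d\psi_0=\nabla\log\vartheta(z)\cdot\omega .
\end{equation}
The projector $\Pi=\psi_0\psi_0^*$ is single-valued and equals $E_\alpha$
at $\infty_\alpha$, and $\Pi\,d\lambda$ is holomorphic over finite
$\lambda$. Hence $\sum_{\pi(p)=\lambda}\mu(p)\Pi(p)$ is a matrix of the
form $M$, with spectral curve $C$, eigenvector $\psi_0$, and residues
\begin{equation}\label{theta}
  (\calA_i)_{\alpha\beta}=\sum_{p'\in\pi^{-1}(T_i)}\Res_{p=p'}\,
  \frac{\mu(p)\,\vartheta\bigl(z+\int_{\infty_\alpha}^p\omega\bigr)\,
        \vartheta\bigl(z+\int_p^{\infty_\beta}\omega\bigr)}
       {\vartheta(z)^2E(p,\infty_\alpha)E(\infty_\beta,p)\,d\zeta} .
\end{equation}

Let $\calP$ be the set of all $(x,A_1,\dots,A_N)$ with given exponents and
smooth spectral curve, modulo conjugation by diagonal matrices. The vector
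fields $X_j$ and $\rd_j$ descend to $\calP$.

\begin{lemma}\label{coord}
$\calP$ is a complex manifold. Formula (\ref{theta}) identifies it
biholomorphically with the family of the complements of the theta divisors
in the Jacobians $\bfC^g/(\bfZ^g+\calT\bfZ^g)$.
\end{lemma}

\begin{proof}
Beauville's theorem \cite{Be} says that, for smooth $C$, conjugacy classes
of polynomial matrices of degree $\le N$ with characteristic polynomial
$F$ correspond bijectively to line bundles $\calL$ of degree $g-1$ without
sections. The matrix is that of multiplication by $y$ in a basis of
$H^0(\calL\otimes\pi^*\mathcal O(1))$. The kernels
$\calS(\cdot,\infty_\alpha)$ are such a basis for the bundle labelled by
$z$. Fixing the leading coefficient to be $U$ leaves only diagonal
conjugations. So (\ref{theta}) is a bijection.

If $A_i$ had an eigenspace of dimension two or more, $C$ would be
singular. Hence $A_i$ lies in a regular orbit, of dimension $r^2-r$. The
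diagonal torus modulo scalars acts freely because $F$ is irreducible, so
its moment map $(\kappa_\alpha)$ is a submersion. Thus $\calP$ is a
manifold of dimension $m+N(r^2-r)-2(r-1)=m+2g$. A holomorphic bijection
between manifolds of equal dimension is biholomorphic.
\end{proof}

All these constructions, and those of the next section, depend
holomorphically on the exponents, also where some $\theta_{i\alpha}$
coincide.

\section{Adiabatic Invariants}

We now correct $Z_0$ to a formal constant of motion. Locally, $M$ is
conjugate to the matrix of Section 3 by a diagonal matrix independent of
$\lambda$. We absorb this matrix into $\psi_0$ and $\psi_0^*$, which does
not affect (\ref{berry}).

Away from the poles and ramification points there are unique formal series
$\psi=\sum\eps^k\psi_k$ and $w=\mu+\sum_{k\ge1}\eps^kw_k$ with
\begin{equation}\label{wkb}
  (M-\eps\rd_\lambda-w)\psi=0,\qquad \psi_0^*\psi=1 .
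\end{equation}
Indeed $M-\mu$ is invertible on $\ker\Pi$, and (\ref{wkb}) is the
recursion
\begin{equation}\label{rec}
\begin{split}
  w_{k+1}&=-\psi_0^*\rd_\lambda\psi_k,\\
  (M-\mu)\psi_{k+1}&=(1-\Pi)\rd_\lambda\psi_k
     +\sum_{l=1}^kw_l\psi_{k+1-l}.
\end{split}
\end{equation}
The $w_k$ are meromorphic functions on $C$, and $\psi$ has the same
multipliers as $\psi_0$. Multiplying $\psi_0$ by a scalar function $s$
replaces $(\psi,w)$ by $(s\psi,\,w-\eps\,\rd_\lambda\log s)$. So for
$k\ge2$, $w_k$ depends only on the point of $\calP$. Define
\begin{equation}\label{Z}
\begin{split}
  Z_1&=-\bigl(\nabla\log\vartheta(z),\
        \calT\nabla\log\vartheta(z)+2\pi\ii z\bigr),\\
  Z_k&=\Bigl(\oint_{\sfA_I}w_k\,d\lambda,\
        \oint_{\sfB_I}w_k\,d\lambda\Bigr)\qquad(k\ge2).
\end{split}
\end{equation}
Under $z\mapsto z+k+\calT l$ with $k,l\in\bfZ^g$, the vector $Z_1$ changes
by $2\pi\ii(l,-k)$.

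\begin{lemma}\label{gevrey}
For $k\ge2$, $Z_k$ does not change when a cycle is moved across a
ramification point. It is holomorphic, and on each compact set there is a
constant $\Lambda$ with $|Z_k|\le\Lambda^{k+1}k!$ for all $k\ge2$.
\end{lemma}

\begin{proof}
Let $p$ have ramification index $n$ and lie over
$\lambda_0\ne T_i,\infty$. Near $\lambda_0$, the $n$ eigenvalues that meet
at $p$ are separated from the others. Solving a Sylvester equation at each
order gives a formal gauge transformation, holomorphic at $\lambda_0$,
that splits off an $n\times n$ block $M'$. In this gauge the $n$ series
$\psi$ belonging to these eigenvalues lie in that block. They form a
matrix $\Psi$, and (\ref{wkb}) gives
\[
  \sum_{n\text{ sheets}}w=\Tr M'-\eps\,\rd_\lambda\log\det\Psi .
\]
A turn around $\lambda_0$ permutes the columns of $\Psi$ up to sign. So
$\log(\det\Psi/\det\Psi|_{\eps=0})$ has single-valued coefficients, and
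$\Res_pw_k\,d\lambda=0$ for $k\ge2$. Locally on $\calP$ we may therefore
use contours with fixed projections that avoid the branch values. This
shows that $Z_k$ is holomorphic.

Cover these contours by finitely many small discs. On each disc put
$\|u\|_k=\sup\Delta^k|u|$, where $\Delta\le1$ is the distance to the
boundary. Cauchy's inequality gives Nagumo's estimate
$\|\rd_\lambda u\|_{k+1}\le e(k+1)\|u\|_k$. Also
$w_{k+1}=(\rd_\lambda\psi_0^*)\psi_k$ for $k\ge1$. By (\ref{rec}), the
numbers $u_k=\|\psi_k\|_k/k!$ satisfy
\[
  u_{k+1}\le\Lambda_0\Bigl(u_k+\sum_{l=0}^ku_lu_{k-l}\Bigr)
\]
with $\Lambda_0$ locally uniform on $\calP$. They are majorized by the
Taylor coefficients of the solution of $u=u_0+\Lambda_0s(u+u^2)$ that is
holomorphic at $s=0$. Hence they grow at most geometrically.
\end{proof}

\begin{lemma}\label{cons}
$X_jZ_0=0$ and $X_jZ_{k+1}+\rd_jZ_k=0$ for $k\ge0$. Consequently, along
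any solution of (\ref{jmms}) in $\calP$,
\begin{equation}\label{drift}
  d\sum_{k=0}^n\eps^kZ_k=\eps^n\sum_j\rd_jZ_n\,dx_j .
\end{equation}
\end{lemma}

\begin{proof}
Apply $D_j$ to (\ref{wkb}) at fixed $\lambda$ and use (\ref{jmms}). This
gives
\[
  (M-\eps\rd_\lambda-w)(D_j\psi-W_j\psi)=(D_jw)\psi .
\]
Expand $D_j\psi-W_j\psi$ in the basis formed by the series $\psi$ on the
$r$ sheets, and let $s$ be its coefficient on the given sheet. The
corresponding component of the last equation is
$D_jw=-\eps\,\rd_\lambda s$.

Along a cycle $\gamma$ the series $\psi$ is multiplied by
$\pm e^{\nu_\gamma}$, where $\nu_{\sfA_I}=0$ and
$\nu_{\sfB_I}=-2\pi\ii z_I$. Hence $s$ increases by $D_j\nu_\gamma$, and
\[
  D_j\Bigl(\oint_\gamma w\,d\lambda+\eps\nu_\gamma\Bigr)=0 .
\]
By (\ref{berry}) and (\ref{rec}),
$w_1d\lambda=-\nabla\log\vartheta\cdot\omega$. So the expressions in
parentheses are the components of $\sum\eps^kZ_k$. Comparing powers of
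$\eps$ proves the first claim, and (\ref{drift}) follows by telescoping.
\end{proof}

Since $Z_1^b-\calT Z_1^a=-2\pi\ii z$, the case $k=0$ and (\ref{db}) give
\begin{equation}\label{fast}
  X_jz=V_j,\qquad \rd_ja=(\nabla^2\log\vartheta)V_j .
\end{equation}

\section{Modulation Equation and Prepotential}

Put $\rho=\re Z_0\in\bfR^{2g}$. At fixed $x$ we have
$\delta\rho=(\re\delta a,\re\calT\delta a)$. Since $\im\calT>0$, the pair
$(x,\rho)$ is a system of real coordinates on the space of curves.
Krichever's modulation equation \cite{Kr} is $\rho=\mathrm{const}$. We
call its solutions \emph{leaves} and write
\[
  Z_0=\rho+\ii J(x,\rho).
\]
Along a leaf, (\ref{db}) and its real part become
\begin{equation}\label{leaf}
  dJ^b-\calT dJ^a=2\pi v,\qquad
  da=-2\pi\ii\,(\im\calT)^{-1}\im v .
\end{equation}
In terms of differentials, the variation of $dS$ at fixed $\lambda$ is
\begin{equation}\label{mod}
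  \sum_jd\Omega_j\,dx_j-2\pi\ii\;\omega\cdot(\im\calT)^{-1}\im v .
\end{equation}
Takasaki's equation \cite{T2} is $da=0$, which is (\ref{mod}) without the
last term.

The duality considered in \cite{T2} survives. Harnad's dual problem
\cite{Ha} has the same curve and the differential
$-\lambda\,d\mu=dS-d(\lambda\mu)$. Hence it has the same $Z_0$, the same
leaves and the same $J$.

We shall work on a \emph{chart}. It consists of a simply connected domain
$\calD\subset\tilde\calX$, a ball $R\subset\bfR^{2g}$, and a smooth family
of pairwise distinct smooth curves $h(x,\rho)$ over $\calD\times R$, with
continuously chosen cycles, such that $\re Z_0=\rho$. The family also
depends smoothly on the exponents, which range over a small ball and are
not displayed. The domain $\calD$ need not be small. By the implicit
function theorem, a chart exists around any embedded arc in $\tilde\calX$
along which a leaf continues through smooth curves.

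On a chart there is a prepotential $\calF$, locally a holomorphic function
of $(x,a)$, with
\begin{equation}\label{F}
  d\calF=\sum_jH_j\,dx_j+\frac{b\cdot da}{2\pi\ii}.
\end{equation}
Up to normalization it is that of \cite{T2}. To see that the right side is
closed, note that the $da\,da$ terms cancel because $\calT$ is symmetric,
and the mixed terms cancel by (\ref{db}) and (\ref{V}). By (\ref{fast}),
the derivative of $H_k$ in $x_j$ at fixed $a$ is
$\rd_jH_k-V_k\cdot(\nabla^2\log\vartheta)V_j$, which is symmetric in $j$
and $k$.

The real counterpart of $\calF$ is
\[
  \Phi(x,\rho)=\re\calF-\frac{\rho^b\cdot J^a}{2\pi}.
\]
Along a leaf, (\ref{F}) gives $d\Phi=\re\sum H_jdx_j$, and (\ref{leaf})
gives $\rd a/\rd\bar x_k=\pi(\im\calT)^{-1}\bar V_k$. Together with
(\ref{V}) this yields
\begin{equation}\label{varpi}
  \frac{\ii}{\pi}\rd\bar\rd\Phi
  =\frac{\ii}{2}\sum_{j,k}V_j\cdot(\im\calT)^{-1}\bar V_k\;
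     dx_j\wedge d\bar x_k=:\varpi .
\end{equation}

\section{Avoiding the Theta Divisor}

Write $z=\varphi^b-\calT\varphi^a$ with
$\varphi\in\bfR^{2g}/\bfZ^{2g}$. The function
\[
  \nth=\exp\bigl(-\pi\varphi^a\cdot(\im\calT)\varphi^a\bigr)\,
        |\vartheta(z)|
\]
is periodic in $\varphi$. By Lemma \ref{coord}, a point of $\calP$ over
the chart is a pair $(x,\xi)$ with $\xi=(\rho,\varphi)$ and $\nth>0$.

For $c\in\bfC^{2g}$ with $\re c\in R$, we define the \emph{modulated
motion} by
\begin{equation}\label{model}
  \xi_c(x)=\bigl(\re c,\ \varphi_c(x)\bigr),\qquad
  \varphi_c(x)=\frac{J(x,\re c)-\im c}{2\pi\eps}.
\end{equation}
It crosses the theta divisor on the scale $\eps$. Let $\calG_\delta(c)$ be
the set of $x\in\calD$ such that $\nth\ge\delta$ at $(x,\xi_c(x))$. We
need to travel inside such sets.

\begin{lemma}\label{paths}
Let $K\subset\calD$ and $R_0\subset R$ be compact, and let
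$\re c\in R_0$. For small $\eps$ the following hold, with constants
independent of $\eps$ and $c$.
\begin{itemize}
\item[(a)] There is $\delta_0>0$ such that every $x\in K$ is the centre of
a disc in the $U_1$-direction, of radius between $\eps/2$ and $\eps$,
whose boundary lies in $\calG_{\delta_0}(c)$.
\item[(b)] Given $\delta,\ell>0$, there is $\delta'>0$ such that any two
points of $K\cap\calG_\delta(c)$ at distance at most $\ell\eps$ are joined
in $\calG_{\delta'}(c)$ by a path of length $O(\eps)$.
\item[(c)] Given $\delta>0$, there are $\delta'>0$ and a compact set
$K'\subset\calD$ such that any two points of $K\cap\calG_\delta(c)$ are
joined in $K'\cap\calG_{\delta'}(c)$ by a path of length $O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x_*\in K$. Change $c$ by an element of $2\pi\ii\eps\bfZ^{2g}$ so that
$\varphi_*=\varphi_c(x_*)$ lies in $[0,1]^{2g}$. Let $z_*$ be the
corresponding value of $z$, and put $Vt=\sum V_jt_j$, with $V_j$ evaluated
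at $(x_*,\re c)$. By (\ref{leaf}), for bounded $t\in\bfC^m$ the modulated
motion at $x_*+\eps t$ has
\begin{equation}\label{linear}
  z=z_*+Vt+O(\eps),\qquad \calT=\calT(x_*,\re c)+O(\eps).
\end{equation}
So in (a) and (b) it suffices to bound $|\vartheta(z_*+Vt)|$ from below.
This function does not involve $\eps$, and its parameters
$(x_*,\re c,\varphi_*)$ range over a compact set.

For (a) we use a theorem of Segal and Wilson \cite{SW,BV}. For any point
$p$ of a compact Riemann surface, with local coordinate $\zeta$, and any
$z\in\bfC^g$, the function
$s\mapsto\vartheta(z+s\,(\omega/d\zeta)(p))$ has finite order of vanishing
at $s=0$. By (\ref{V}), $\vartheta(z_*+sV_{U_1})$ is therefore not
identically zero. Some circle $|s|=s_0\in[1/2,1]$ contains none of its
zeros. The same circle serves for nearby parameters, and compactness gives
$\delta_0$.

For (b), let the points be $x_*$ and $x_*+\eps t$. Add $t$ to the
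parameters, subject to $|t|\le\ell$ and to $\nth\ge\delta/2$ at both $z_*$
and $z_*+Vt$. This is again a compact set. The entire function
$\vartheta(z_*+sVt)$ of $s$ is nonzero at $0$ and $1$, so some polygon
joins $0$ to $1$ and misses its zeros. The same polygon serves for nearby
parameters, and finitely many polygons suffice.

For (c), join the points by a path of bounded length in a fixed compact
subset of $\calD$. Mark $O(1/\eps)$ points on it at spacing at most
$\eps$. Move the intermediate ones into $\calG_{\delta_0}(c)$ by (a), and
connect consecutive points by (b).
\end{proof}

\section{Asymptotics of Solutions}

We can now state the main results. Fix a chart, compact sets
$K\subset\calD$ and $R_0\subset R$, and $\delta>0$. In this section and
the next, we consider any solution of (\ref{jmms}) that satisfies the
following condition.

\medskip\noindent
(H)\quad At some $x_0\in K$ the solution lies over the chart, with
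$\rho\in R_0$ and $\nth\ge\delta$.
\medskip

\noindent
Any fixed initial value with a smooth spectral curve satisfies (H) for
suitable choices. We put
\begin{equation}\label{c}
  c=(Z_0+\eps Z_1)\big|_{x=x_0},
\end{equation}
which is explicit by (\ref{Z}). All statements hold for sufficiently small
$\eps$, uniformly in the solution, in $x_0$, and in the exponents on
compact sets. In particular the exponents may be $\eps$ times fixed
numbers. This is the limit of large $U$ and $A_i$ for the equation without
a parameter.

\medskip
\noindent{\bf 1.} \emph{The solution is a modulated Abelian function. At
every $x\in K\cap\calG_\delta(c)$ it is holomorphic and lies over the
chart, and its coordinates $\xi(x)$ satisfy}
\begin{equation}\label{main1}
  \xi(x)=\xi_c(x)+O(\eps),\qquad
  Z_0+\eps Z_1\equiv c+O(\eps^2)\mod 2\pi\ii\eps\bfZ^{2g}.
\end{equation}
\emph{Thus, after conjugation by a diagonal matrix,
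$A_i(x)=\calA_i+O(\eps)$. Here $\calA_i$ is (\ref{theta}) on the curve
$h(x,\re c)$, with}
\[
  z=\frac{(b-c^b)-\calT(a-c^a)}{2\pi\ii\eps}
\]
\emph{reduced to a fundamental parallelotope of the period lattice.}

\medskip
\noindent{\bf 2.} \emph{The multiscale expansion holds to all orders, with
an exponentially small remainder. There are $\eta>0$ and maps $\Xi_\eps$,
independent of the solution, and a constant $\tilde c=c+O(\eps^2)$, such
that on $K\cap\calG_\delta(c)$}
\begin{equation}\label{main2}
  \xi(x)=\Xi_\eps\bigl(x,\xi_{\tilde c}(x)\bigr)+O(e^{-\eta/\eps}).
\end{equation}
\emph{The maps have a uniform asymptotic expansion
$\Xi_\eps(x,\xi)\sim\xi+\sum_{k\ge1}\eps^k\Xi^{(k)}(x,\xi)$. Its
coefficients are smooth where $\nth>0$ and depend only on the chart.}

\medskip
Substituting (\ref{main2}) into (\ref{theta}) gives a series
$A_i^{(0)}+\eps A_i^{(1)}+\cdots$ of the kind postulated in \cite{T2},
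with the fast variables entering through the phases $\varphi_{\tilde c}$.

\begin{proof}[Proof of 1 and 2]
We first fix the constants. Take compact sets $R_1,R_2\subset R$ with
$R_0$ in the interior of $R_1$ and $R_1$ in the interior of $R_2$. Apply
Lemma \ref{paths}(c) to $K$, $R_1$ and $\delta/2$. This gives
$K'\supset K$ and $\delta'\le\delta/2$. The set
\[
  Q=\{x\in K',\ \rho\in R_2,\ \nth\ge\delta'/2\}\subset\calP
\]
is compact. Take $\Lambda$ from Lemma \ref{gevrey} for a compact
neighbourhood of $Q$, and put
\[
  n=\lfloor1/(e\Lambda\eps)\rfloor,\qquad
  Z^\eps=\sum_{k=0}^n\eps^kZ_k=Z_0+\eps\tilde Z .
\]
For $k\le n$, the bounds $\eps^k\Lambda^{k+1}k!$ decrease at least by a
factor $e$ at each step. By Cauchy's inequality, on a neighbourhood of $Q$
the function $\tilde Z$ has the asymptotic expansion
$Z_1+\eps Z_2+\cdots$ together with all derivatives, and
\begin{equation}\label{small}
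  \eps^n\rd_jZ_n=O(e^{-n}).
\end{equation}

Next we use $Z^\eps$ as coordinates. Let $\Psi_\eps(x,\xi)$ be the point
(\ref{model}) with $c$ replaced by $Z^\eps(x,\xi)$. Explicitly,
\[
  \Psi_\eps(x,\xi)=\Bigl(\rho+\eps\re\tilde Z,\
   \frac{J(x,\rho+\eps\re\tilde Z)-J(x,\rho)}{2\pi\eps}
   -\frac{\im\tilde Z}{2\pi}\Bigr).
\]
The ambiguity of $Z_1$ shifts the second component by integers, so
$\Psi_\eps$ is well defined. The right side is a smooth function of
$(\eps,x,\rho,\tilde Z)$, also at $\eps=0$. Hence $\Psi_\eps$ has an
asymptotic expansion with all derivatives. Its leading term is
$(\rho,\varphi')$, where
\[
  2\pi\ii\,\varphi'=(1+\ii\,\rd_\rho J)\re Z_1-Z_1 .
\]
The first term on the right is a variation of $Z_0$ at fixed $x$, so it
has the form $(u,\calT u)$. Therefore
\[
  2\pi\ii(\varphi'^{\,b}-\calT\varphi'^{\,a})
   =-(Z_1^b-\calT Z_1^a)=2\pi\ii z,
\]
that is, $\varphi'=\varphi$. So $\Psi_\eps(x,\xi)=\xi+O(\eps)$ with all
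derivatives. For small $\eps$ the map $\Psi_\eps(x,\cdot)$ has a uniformly
Lipschitz inverse $\Xi_\eps(x,\cdot)$ near $Q$. The expansion of
$\Xi_\eps$ is obtained by formal inversion, and its coefficients involve
only $J$ and the $Z_k$.

Finally we follow the solution. Let $\tilde c$ be the value of $Z^\eps$ at
$x_0$. Then $\tilde c=c+O(\eps^2)$, so that
$\xi_{\tilde c}=\xi_c+O(\eps)$ and $\re\tilde c\in R_1$. Also
$\xi_{\tilde c}(x_0)=\Psi_\eps(x_0,\xi(x_0))=\xi(x_0)+O(\eps)$. Hence
$x_0$ and any given point of $K\cap\calG_\delta(c)$ both lie in
$\calG_{\delta/2}(\tilde c)$. Join them by a path of bounded length in
$K'\cap\calG_{\delta'}(\tilde c)$, and continue the solution along it.

As long as the solution stays in $Q$, (\ref{drift}) and (\ref{small}) give
$Z^\eps=\tilde c+O(e^{-n})$. Therefore
\begin{equation}\label{boot}
  \Psi_\eps(x,\xi(x))=\xi_{\tilde c}(x)+O(e^{-n}/\eps).
\end{equation}
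In particular $\xi(x)=\xi_{\tilde c}(x)+O(\eps)$. For small $\eps$ this
keeps $\rho$ in the interior of $R_2$ and keeps $\nth\ge3\delta'/4$. So
the solution never leaves $Q$, and it reaches the end of the path.

The lift from $\calP$ to the matrices $A_i$ requires only a linear
equation for a diagonal factor, so the $A_i$ are holomorphic along the
path. By the Painlev\'e property the result does not depend on the path.
Applying $\Xi_\eps$ to (\ref{boot}) gives (\ref{main2}) for any
$\eta<1/(e\Lambda)$. Since $Z^\eps=Z_0+\eps Z_1+O(\eps^2)$ on $Q$, we also
obtain (\ref{main1}).
\end{proof}

\noindent{\bf 3.} \emph{The modulation is governed by the real equation.
Let $\eps\to0$, with the exponents converging and $\rho(x_0)\to\rho_*$.
Then the spectral curves converge to the leaf $h(x,\rho_*)$, uniformly on
$K\cap\calG_\delta(c)$. The limit satisfies $da=0$ along a path if and
only if $\im v=0$ along that path. It does not satisfy $da=0$ on any open
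set of times, whichever symplectic basis is chosen.}

\begin{proof}
Convergence follows from (\ref{main1}), and the criterion from
(\ref{leaf}). The form $v$ is complex linear, so $\im v=0$ on an open set
would force $v=0$. This contradicts (\ref{V}), which holds in every basis.
\end{proof}

By Lemma \ref{paths}(a), for $\delta\le\delta_0$ the set $\calG_\delta(c)$
comes within $\eps$ of every point of $K$. So the limit is determined
throughout the interior of $K$. The suitable symplectic basis assumed in
\cite{T2} can thus exist only along paths, namely those on which it makes
the frequency $v$ real.

\section{Tau Function and Poles}

The next results hold on all of $K$, including the poles of the solution.
Quantities depending on the curve are evaluated on the leaf $\rho=\re c$
unless stated otherwise, and $\nth$ is evaluated on the modulated motion
$\xi_c$. We normalize $\tau$ by $\eps^2\log|\tau(x_0)|=\Phi(x_0)$. Since
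$c$ does not depend on $K$ or $\delta$, we may use (\ref{main1}) with a
larger $K$ and a smaller $\delta$.

\medskip
\noindent{\bf 4.} \emph{On the fast scale, $\tau$ is a theta function. Let
$x_*\in K$, and choose $c$ modulo $2\pi\ii\eps\bfZ^{2g}$, $z_*$ and $V$ as
in (\ref{linear}). There is a constant $\tau_*\ne0$ such that, uniformly
in $x_*$ and for $t$ in any fixed ball $|t|\le\ell$,}
\begin{equation}\label{loc}
  \tau(x_*+\eps t)=\tau_*\,e^{\calF(x_*+\eps t,\,c^a)/\eps^2}
   \bigl(\vartheta(z_*+Vt)+O(\eps)\bigr).
\end{equation}

\begin{proof}
By (\ref{model}),
\begin{equation}\label{ca}
  c^a=a(x_*,\re c)-2\pi\ii\eps\,\varphi_*^a .
\end{equation}
So $(x_*+\eps t,c^a)$ is within $O(\eps)$ of the leaf, and $\calF$ is
defined there. Put
$u(t)=\tau(x_*+\eps t)\exp(-\calF(x_*+\eps t,c^a)/\eps^2)$. This function
is holomorphic.

Let $x=x_*+\eps t$ lie in $\calG_{\delta'}(c)$ for some fixed $\delta'$.
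By (\ref{Z}), (\ref{linear}) and (\ref{main1}), the $\sfA$-periods of the
actual spectral curve are
$c^a+\eps\nabla\log\vartheta(z_*+Vt)+O(\eps^2)$. By (\ref{V}),
\begin{equation}\label{dtau}
  \eps^2\frac{\rd\log\tau}{\rd x_j}
   =H_j(x,c^a)+\eps V_j\cdot\nabla\log\vartheta(z_*+Vt)+O(\eps^2).
\end{equation}
By (\ref{F}), the $t$-gradient of $\log(u/\vartheta(z_*+Vt))$ is therefore
$O(\eps)$ at such points.

Lemma \ref{paths}(a) gives $t_0$ with $|t_0|\le1$ and
$x_*+\eps t_0\in\calG_{\delta_0}(c)$. Put
$\tau_*=u(t_0)/\vartheta(z_*+Vt_0)$. Integration along the paths of Lemma
\ref{paths}(b) gives $u/\tau_*-\vartheta(z_*+Vt)=O(\eps)$ at all points of
$\calG_{\delta_0}(c)$ with $|t|\le\ell+1$. The left side is holomorphic.
The maximum principle on the discs of Lemma \ref{paths}(a) extends the
estimate to all $|t|\le\ell$.
\end{proof}

\noindent{\bf 5.} \emph{On the slow scale, the growth of $\tau$ is given
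by $\Phi$. There is a constant $\Lambda_1$ such that, everywhere on $K$,}
\begin{equation}\label{size}
  \Lambda_1^{-1}\nth-\Lambda_1\eps\ \le\ |\tau|\,e^{-\Phi/\eps^2}\ \le\
  \Lambda_1\nth+\Lambda_1\eps .
\end{equation}
\emph{In particular, poles of the solution occur only where
$\nth=O(\eps)$.}

\begin{proof}
Take $t=0$ in (\ref{dtau}) and use (\ref{ca}). On $\calG_{\delta'}(c)$
this gives
\[
  d\log|\tau|=\frac{d\Phi}{\eps^2}+\frac1\eps
   \re\bigl[(\nabla\log\vartheta-2\pi\ii\varphi^a)\cdot v\bigr]+O(|dx|).
\]
On the other hand, $d\varphi^b-\calT d\varphi^a=v/\eps$ by (\ref{leaf}).
Differentiating the definition of $\nth$ shows that the middle term equals
$d\log\nth+O(|dx|)$, where the error comes from the variation of $\calT$.
Integrate from $x_0$ along the paths of Lemma \ref{paths}(c). We find that
$\log|\tau|-\Phi/\eps^2$ is bounded on compact parts of
$\calG_{\delta_0}(c)$, uniformly in $\eps$.

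Now let $x_*\in K$ be arbitrary. By (\ref{F}) and (\ref{ca}), the function
$(\re\calF(x,c^a)-\Phi(x))/\eps^2$ has bounded $t$-gradient for
$x=x_*+\eps t$ and bounded $t$. Comparing with the point $t_0$ of the
previous proof, we obtain
\begin{equation}\label{compare}
  \log|\tau|-\Phi/\eps^2=\log|u(t)/\tau_*|+O(1).
\end{equation}
At $t=0$, this and (\ref{loc}) give (\ref{size}).
\end{proof}

\noindent{\bf 6.} \emph{The poles are equidistributed with respect to the
form $\varpi$ of (\ref{varpi}). For every $C^2$ form $\chi$ of bidegree
$(m-1,m-1)$ supported in $K$,}
\begin{equation}\label{poles}
  \int_{\{\tau=0\}}\chi=\frac1{\eps^2}\int\varpi\wedge\chi
    +O(\|\chi\|_{C^2}),
\end{equation}
\emph{where the divisor is counted with multiplicities.}

\begin{proof}
The function $\log|u/\tau_*|$ is plurisubharmonic. By (\ref{loc}) it is
bounded above on $|t|\le3$, and it is bounded below at $t_0$. The mean
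value inequality on $|t-t_0|\le2$ bounds its $L^1$ norm on $|t|\le1$.
Cover $K$ by $O(\eps^{-2m})$ balls of radius $\eps$ and use
(\ref{compare}). It follows that $\log|\tau|-\Phi/\eps^2$ is bounded in
$L^1(K)$. By the Poincar\'e-Lelong formula, the divisor of $\tau$ is the
current $(\ii/\pi)\rd\bar\rd\log|\tau|$. Integration by parts and
(\ref{varpi}) give (\ref{poles}).
\end{proof}

\section{Conclusion}

We have proved that the JMMS equation is a slow modulation of its
isospectral problem wherever the modulated curve is smooth. The real parts
of the periods of $dS$ are the adiabatic invariants, and the imaginary
parts divided by $\eps$ are the phases. The holomorphic family of
\cite{T2}, with fixed $\sfA$-periods, keeps a role: its prepotential is
the exponent in the local formula (\ref{loc}). However, the value $c^a$ in
that formula has to be shifted by elements of $2\pi\ii\eps\bfZ^g$ as $x_*$
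moves. These shifts add up to the last term of (\ref{mod}).

Some questions are not settled here. We have expressed $c$ through initial
values and not through monodromy data, which is possible in genus one
\cite{FIKN,Sh}. We have not followed solutions through places where the
curve degenerates. Nor have we identified the bounded factor in
(\ref{size}), which the formal series of \cite{EM,BE} attribute to the
genus one free energy.

It would also be natural to treat other isomonodromic systems. The
arguments of Section 4 rest mainly on the zero-curvature equation, and
should carry over. The irregular singular point was essential in Lemma
\ref{paths}(a), where it supplies a flow that cannot stay inside the theta
divisor. For the Schlesinger equation this step needs a substitute.

\end{document}
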